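# Lifting small sumsets from $\mathbb Z/p\mathbb Z$ to $\mathbb Z$: the $3k-4$ conjecture within a factor of three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A,B\subseteq\mathbb Z/p\mathbb Z$ with $|A+B|=|A|+|B|+r$. The $3k-4$ conjecture predicts that $A$, $B$ and the complement of $A+B$ lie in short arithmetic progressions once each has at least $r+4$ elements. We prove this, for every prime, once each has at least $3(r+3)$ elements. The optimal threshold $r+3$ suffices for one set when the other two have at least $5(r+2)$ elements. The proof uses no exponential sums. It lifts the sumset successively modulo $p^2,p^3,\dots$ by linear algebra in $\mathbb F_p[[\tau]]$.

## 1. Introduction

Critical pair theory, as developed by Vosper, Kemperman and Hamidoune [H], describes the pairs with $|A+B|=|A|+|B|-1$. Its main open extension in groups of prime order is the following conjecture of Hamidoune, Serra and Zémor [HSZ]. See [G2] for the boundary cases.

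> **Conjecture.** Let $p$ be prime, let $A,B\subseteq\mathbb Z/p\mathbb Z$, let $C$ be the complement of $-(A+B)$, and write $|A+B|=|A|+|B|+r$. If $A,B,C$ are nonempty and have at least $r+4$ elements each, then
>
> $(\ast)$ there are arithmetic progressions $P_A,P_B,P_C$ with a common difference such that $S\subseteq P_S$ and $|P_S|\le|S|+r+1$ for $S=A,B,C$.

The case $A=B$ is Freiman's $3k-4$ theorem modulo $p$.

**Previous results.** For general pairs with $|A|\ge|B|$ and no restriction on relative size, the best results are those of Grynkiewicz [G2]. He proved $(\ast)$ in two ranges:

- $r\le0.0527|B|-3$ and $|C|\ge9(r+3)$;
- $r\le0.01|B|-3$ and $|C|\ge r+3$.

The second improves a theorem of Serra and Zémor [SZ]. The conjecture is also known for $r\le cp-1.2$, where $c=1.4\cdot10^{-63951}$ (see [G2]).

For $A=B$, writing $2A=A+A$, the main known ranges are as follows, with lower-order terms omitted.

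| Authors | Doubling at most | Density condition |
|---|---|---|
| Candela, González-Sánchez, Grynkiewicz [CGG] | $2.136$ | $\lvert 2A\rvert\le 3p/4$ |
| Freiman, improved by Rødseth [R] | $2.4$ | $\lvert A\rvert\le p/10.7$ |
| Lev, Shkredov [LSh] | $2.59$ | $\lvert A\rvert<0.0045p$ |
| Lev, Serra [LSe] | $2.7652$ | $\lvert A\rvert<1.25\cdot10^{-6}p$ |
| Green, Ruzsa [GR] | $3$ | $\lvert A\rvert<10^{-215}p$ |

**New results.**

**Theorem 1.** *Let $p$ be prime, let $A,B\subseteq\mathbb Z/p\mathbb Z$ be nonempty with $|A+B|=|A|+|B|+r<p$, and let $C$ be the complement of $-(A+B)$. Let $n_1\le n_2\le n_3$ be the sizes of $A,B,C$ in increasing order. Then $(\ast)$ holds in each of the following cases:*

1. *$n_1\ge3(r+3)$;*
2. *$n_1\ge r+3$ and $n_2\ge5(r+2)$;*
3. *$n_1\ge\frac52(r+3)$ and $n_3\ge6(r+2)$.*

Case 1 replaces Grynkiewicz's constants $0.0527$ and $9$ by $1/3$ and $3$. Case 2 replaces $0.01$ by $1/5$ at the optimal density. It also gives the full conjectured range $|A+B|\le|A|+2|B|-3$ whenever $|A|,|C|\ge5(r+2)$. Its threshold $r+3$ cannot be lowered: take $B$ to be an interval of length $r+2$ and $A$ a union of two distant intervals. Case 3 extends Freiman's $2.4$-theorem to distinct summands of arbitrary relative size.

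**Corollary 2.** *A nonempty set $A\subseteq\mathbb Z/p\mathbb Z$ lies in a progression with at most $|2A|-|A|+1$ terms if either*

- *$|2A|\le\frac73|A|-3$ and $|A|\le0.3p$, or*
- *$|2A|\le2.4|A|-3$ and $|A|\le p/4.8$.*

This is immediate from cases 1 and 3. Section 6 gives applications to sum-free sets and to tori.

The full conjecture is not proved here. For $A=B$, Theorem 1 does not supersede the last three rows of the table.

**Method.** We replace sets by spaces of power series. If the additive relations of $(A,B)$ can be lifted modulo $q=p^\nu$ but not modulo $pq$, then a certain space of triple products is large. An isoperimetric inequality for subspaces shows that it is small.

Several ideas come from earlier work. The symmetric treatment of $A,B,C$ appears in [H] and [BDM]. Lemma 6 uses an extremal choice in the spirit of Hamidoune's atoms and of Petridis [P]. Linear versions of addition theorems were developed in [HLX, BSZ]. The use of two functions with as many common zeros as possible is borrowed from Castelnuovo theory [EH].

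Apart from the Cauchy–Davenport inequality, the proof of Theorem 1 quotes only the $3k-4$ theorem in $\mathbb Z$. The form below is due to Freiman, Lev–Smeliansky, Stanchescu and Bardaji–Grynkiewicz; see [G1, Theorem 7.1] or [G2, Theorem 1.1].

**Theorem Z.** *Let $A,B\subseteq\mathbb Z$ be finite and nonempty with $|A+B|=|A|+|B|+r$. Suppose both have at least $r+3$ elements and one has at least $r+4$. Then $A$ and $B$ lie in progressions with at most $|A|+r+1$ and $|B|+r+1$ terms, and $A+B$ contains a progression with $|A|+|B|-1$ terms, all with the same difference.*

## 2. Trios and lifts

A *trio* is a triple $(A,B,C)$ of nonempty subsets of $\mathbb Z/p\mathbb Z$ with $0\notin A+B+C$. Write $a,b,c$ for the sizes and define the *genus*
$$g=p+1-a-b-c.$$
By Cauchy–Davenport, $g\ge0$. In Theorem 1, $g=r+1$. The trio is *structured* if its sets lie in progressions with a common difference and at most $a+g$, $b+g$, $c+g$ terms.

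Let $q$ be a power of $p$. A *$q$-lift* of $(A,B)$ is a choice of integer representatives $\tilde x$ for $x\in A$ and $\tilde y$ for $y\in B$ such that
$$x+y=x'+y'\ \Longrightarrow\ \tilde x+\tilde y\equiv\tilde x'+\tilde y'\pmod q .$$
It is a *lift* if these congruences are equalities. Every choice of representatives is a $p$-lift.

**Lemma 3.** *If $(A,B)$ has a $q$-lift for every power $q$ of $p$, then it has a lift.*

*Proof.* Fix representatives $x_0,y_0$ and write $\tilde x=x_0+pn_x$ and $\tilde y=y_0+pn'_y$. The required equalities form an integer linear system in $n_x,n'_y$ that is solvable modulo every power of $p$. By the Smith normal form, it has a rational solution with denominators prime to $p$. Multiply all $\tilde x,\tilde y$ by a common denominator congruent to $1$ modulo $p$. ∎

**Lemma 4.** *Let $(A,B,C)$ be a trio.*

*(a) If $a\ge g+3$, $b\ge g+2$ and $(A,B)$ has a lift, then the trio is structured.*

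*(b) If the trio is structured and $c\ge g$, then $(A,B)$ has a lift.*

*Proof.* (a) The lifted sumset has $|A+B|\le a+b+g-1$ elements. Apply Theorem Z and reduce modulo $p$. The common difference is prime to $p$ because $a\ge2$. The set $-C$ avoids a progression with $a+b-1$ terms, whose complement is a progression with $c+g$ terms.

(b) The progressions containing $A$ and $B$ have total length at most $a+b+2g\le p+1$. Lift them to integer progressions with a common difference. ∎

## 3. Linearisation

In Sections 3 and 4, $(A,B,C)$ is a trio in which $C$ is the complement of $-(A+B)$, and
$$a\ge g+4,\qquad b\ge g+2 .$$
Put $\ell=|A+B|=a+b-1+g<p$, and fix a $q$-lift of $(A,B)$.

### Power series

All vector spaces are over $\mathbb F_p$. In the field $\mathbb F_p((\tau))$ put
$$\mathcal O=\mathbb F_p[[\tau]],\qquad \mathfrak m^n=\tau^n\mathcal O\quad(n\in\mathbb Z),\qquad I=\mathfrak m^q,\qquad T=1+\tau,\qquad \theta=T\frac{d}{d\tau}.$$
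Then $T^q=1+\tau^q$ and $\theta T^n=nT^n$, and $\theta$ commutes with multiplication by $\tau^q$.

The *order* of a nonzero series is its $\tau$-adic valuation. The *orders of a subspace* are those of its nonzero elements. If $f$ has order $n$ and $p\nmid n$, then $\theta f$ has order $n-1$. A product of subspaces means the span of the products.

If $h$ integers $n$ are distinct modulo $p$, then the corresponding $T^n$ span a space with orders exactly $0,\dots,h-1$. Indeed, the matrix $\binom ni$, $0\le i<h$, is nonsingular modulo $p$ by Vandermonde's determinant. Define
$$U=\langle T^{\tilde x}:x\in A\rangle,\qquad V=\langle T^{\tilde y}:y\in B\rangle,\qquad X=UV+I .$$
These spaces are $\theta$-stable. Their sets of orders are $[0,a-1]$, $[0,b-1]$ and $[0,\ell-1]\cup[q,\infty)$. Put $U^+=U\cap\mathfrak m$ and $V^+=V\cap\mathfrak m$.

**Lemma 5.** *If $U^+V^+\cap I\subseteq\mathfrak m^{q+1}$, then $(A,B)$ has a $pq$-lift.*

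*Proof.* Write $\tilde x+\tilde y=z(x+y)+q\,\kappa(x,y)$, where $z$ is an integer-valued function on $A+B$. Then
$$T^{\tilde x+\tilde y}\equiv T^{z(x+y)}+\kappa(x,y)\tau^q\pmod{\mathfrak m^{q+1}}.$$
Suppose $F:A\times B\to\mathbb F_p$ has sum zero on every row, every column and every fibre of $(x,y)\mapsto x+y$. Then $\sum F(x,y)T^{\tilde x+\tilde y}$ lies in $U^+V^+\cap I$. Hence $\sum F(x,y)\kappa(x,y)=0$ in $\mathbb F_p$.

By linear duality, there are integer-valued functions $f_1,f_2,f_3$ with
$$\kappa(x,y)\equiv f_1(x)+f_2(y)+f_3(x+y)\pmod p.$$
The representatives $\tilde x-qf_1(x)$ and $\tilde y-qf_2(y)$ form a $pq$-lift. ∎

### An isoperimetric inequality for subspaces

For a subspace $V'\subseteq V$ put $\rho(V')=\dim X/(UV'+I)$.

**Lemma 6.** *Let $\eta\ge0$, and suppose that*
$$|A+B|-|A+B'|\le(1+\eta)\,|B\setminus B'|\qquad\text{for all nonempty }B'\subseteq B.\tag{1}$$
*If $V'\subseteq V$ has codimension $e$ with $1\le e<b$, then*
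$$\rho(V')\le e+g\qquad\text{and}\qquad\rho(V')\le e+e\max\Big(\eta,\frac g{b-e}\Big).$$

*Proof.* Orders add under multiplication, so $UV'$ has at least $a+(b-e)-1$ orders below $q$. This gives the first bound.

Among subspaces of codimension between $1$ and $e$, choose $Y$ maximising $\lambda=\rho(Y)/\operatorname{codim}Y$. Put $S=UY+I$, and for $i\ge0$ define
$$Y^{(i)}=\{v\in V:\theta^nv\in Y\text{ for }0\le n<i\},\qquad S^{(i)}=\{\xi\in X:\theta^n\xi\in S\text{ for }0\le n<i\}.$$
The operator $\theta^i$ induces injections
$$Y^{(i)}/Y^{(i+1)}\to V/Y,\qquad S^{(i)}/S^{(i+1)}\to X/S .$$
For $u\in U$ and $v\in Y^{(i)}$, Leibniz's rule gives $uv\in S^{(i)}$ and $\theta^i(uv)\equiv u\,\theta^iv\pmod S$. So if the first injection has image $Y'/Y$, the image of the second contains $(UY'+I)/S$. By the choice of $Y$, this last space has dimension
$$\rho(Y)-\rho(Y')\ge\lambda\dim Y'/Y.$$
Summing over $i$ gives
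$$\rho(Y^{(i)})\ge\dim X/S^{(i)}\ge\lambda\operatorname{codim}Y^{(i)}\qquad\text{for all }i .$$

The chain $Y^{(i)}$ decreases, in steps of dimension at most $e$, to a $\theta$-stable subspace. Since $\theta$ has distinct eigenvalues on $V$, that subspace is spanned by the $T^{\tilde y}$ with $y$ in some $B'\subseteq B$.

If $B'\neq\emptyset$, then (1) gives $\lambda\le1+\eta$. Otherwise the last nonzero $Y^{(i)}$ has codimension at least $b-e$, and the first bound gives $(\lambda-1)(b-e)\le g$. ∎

### Relations and their invariants

Let $t_1=\tau^{a-1}+\cdots$ be the monic element of $U$ of order $a-1$, and put $t_i=\theta^{i-1}t_1$. Then $t_i$ has order $a-i$, and $t_1,\dots,t_a$ is a basis of $U$. For $1\le j\le a$ define
$$X_j=t_1V+\dots+t_jV+I,\qquad R_j=\Big\{(v_1,\dots,v_j)\in V^j:\sum t_iv_i\in I\Big\}.$$
We regard $R_j$ as a subspace of $R_{j+1}$ by appending a zero. Differentiating a relation $M=(v_1,\dots,v_j)$ gives
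$$\theta M=(\theta v_1,\ \theta v_2+v_1,\ \dots,\ \theta v_j+v_{j-1},\ v_j)\in R_{j+1},$$
which has the same last coordinate.

For $1\le j<a$, let $V_j=\{v\in V:t_{j+1}v\in X_j\}$. This is the space of last coordinates of $R_{j+1}$. Differentiation and comparison of orders give $V_1\subseteq V_2\subseteq\dots\subseteq V^+$. Put
$$e_j=\dim V/V_j=\dim X_{j+1}/X_j,\qquad\rho_j=\rho(V_j).$$
Since $\dim X/X_1=\ell-b$, we have
$$e_1\ge e_2\ge\dots\ge e_{a-1}\ge1,\qquad\sum_j(e_j-1)=g.\tag{2}$$

Let $m$ be the first index with $e_m=1$, so that $m\le g+1\le a-3$. For $m\le j<a$, counting dimensions and comparing orders gives
$$V_j=V^+,\qquad X_j=X\cap\mathfrak m^{a-j},\qquad X\cap\mathfrak m=UV^++X_j.\tag{3}$$
Comparing last coordinates gives
$$R_{j+1}=R_j+\theta R_j\qquad(m+1\le j<a).\tag{4}$$

As $e_1\le g+1<b$, the space $V_1$ is nonzero. Let $\beta+1$ be its smallest order. Since $V_1$ has $b-e_1$ orders in $[1,b-1]$, it follows with (2) that
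$$0\le\beta\le e_1-1,\qquad\beta+m\le g+2.\tag{5}$$

The numbers $e_j,\rho_j,m,\beta$ depend only on the ordered pair $(A,B)$, and not on $q$ or the $q$-lift. Indeed, in the monomial bases the multiplication $U\times V\to X/I$ is convolution on $\mathbb Z/p\mathbb Z$. The action of $\theta$ and the orders in $U$ and $V$ depend only on the exponents modulo $p$.

We shall need one computation. Write $(\nu)_i=\nu(\nu-1)\cdots(\nu-i+1)$. Let $1\le j<a$ and $(v_1,\dots,v_{j+1})\in R_{j+1}$, and let $\gamma$ be the coefficient of $\tau$ in $v_{j+1}$. The coefficient of $\tau^{a-j}$ in the relation gives $v_j(0)=-(a-j)\gamma$. Hence, for every integer $\nu$,
$$\sum_{i=1}^{j+1}\theta^{i-1}(\tau^\nu)\,v_i\equiv(\nu)_{j-1}(\nu+1-a)\,\gamma\,\tau^{\nu-j+1}\pmod{\mathfrak m^{\nu-j+2}}.\tag{6}$$

### Duality

Let $\operatorname{res}(f)$ be the coefficient of $\tau^{q-1}$ in $f/T$. For the pairing $(f,h)\mapsto\operatorname{res}(fh)$ we have $(\mathfrak m^n)^\perp=\mathfrak m^{q-n}$. Also $Z^{\perp\perp}=Z$ for every subspace $Z$ lying between two powers of $\mathfrak m$. Put
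$$W=X^\perp,\qquad W_1=\{w\in W:t_2w\in t_1W+I\},\qquad d=\dim W/W_1 .$$
Then $I\subseteq W\subseteq\mathcal O$, $\dim W/I=q-\ell$ and $W_1\subseteq\mathfrak m$.

**Lemma 7.** *We have $d\le g+1$. If $q=p$, then $W=\langle T^z:z\in C\rangle+I$.*

*Proof.* The space $t_1W+t_2W+I$ lies in $\mathfrak m^{a-2}\cap V^\perp$, which has dimension $q-a+2-b$ modulo $I$. Since $X$ has all orders in $[0,a-2]$, we have $W\cap\mathfrak m^{q-a+1}=I$. Thus $t_1W+I$ has dimension $q-\ell$ modulo $I$. Therefore
$$d\le(q-a+2-b)-(q-\ell)=g+1.$$

If $q=p$, then $\operatorname{res}(T^n)=\binom{n-1}{p-1}$ vanishes unless $p\mid n$. So $T^z\in W$ for $z\in C$, and equality follows by counting dimensions. ∎

## 4. The lifting step

Put $E=0$ if $m=1$. Otherwise put
$$E=\min(\rho_1,g+2)+\rho_2+\dots+\rho_{m-1}.$$

**Proposition 8.** *Suppose that*
$$|2A+B|-|A+B|\ge d+\beta+E+2.\tag{7}$$
*Then $(A,B)$ has a $pq$-lift, and $W_1$ contains an element of order $1$.*

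*Proof.* We perturb the basis $t_i$. For $\psi\in\mathfrak m^{-\beta}$ define
$$u_i=t_i+\tau^q\theta^{i-1}\psi,\qquad Z_j=u_1X+\dots+u_jX,\qquad\mu(v_1,\dots,v_j)=\sum u_iv_i .$$
Since $a+\beta<p$, the series $u_i$ has order $a-i$. Also $\theta u_i=u_{i+1}$. The following facts are immediate.

- **(P1)** $\mathfrak m^{q+a-j}\subseteq Z_j\subseteq\mathfrak m^{a-j}$, $\ \theta Z_j\subseteq Z_{j+1}$, and $\mu(\theta M)=\theta\mu(M)$.
- **(P2)** If $M\in R_j$, then $U\mu(M)\subseteq Z_j$. If $M\in R_{j+1}$ has last coordinate $v$, then $u_{j+1}uv\equiv u\mu(M)\pmod{Z_j}$ for all $u\in U$.
- **(P3)** If $\mathfrak m^n\subseteq Z_j$ and $p\nmid n$, then $\mathfrak m^{n-1}\subseteq Z_{j+1}$.

Our aim is to find $\psi\in\mathcal O$ with $\mu(R_{m+1})\subseteq\mathfrak m^{q+a-m-1}$.

**Step 1: a first choice of $\psi$.** Choose $M_0=(-v',v)\in R_2$ with $v=\tau^{\beta+1}+\cdots$. Then $v'=(a-1)\tau^\beta+\cdots$, and
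$$\mu(M_0)=(t_2v-t_1v')+\tau^q(v\,\theta\psi-v'\psi).$$
The map $\psi\mapsto v\,\theta\psi-v'\psi$ sends $\tau^n$ to $(n+1-a)\tau^{n+\beta}+\cdots$. The leading coefficient is nonzero for $-\beta\le n\le a-3-\beta$. So we can choose $\psi\in\mathfrak m^{-\beta}$ with
$$\mu(M_0)\in\mathfrak m^{q+a-2}.\tag{8}$$
Let $s\in[0,\beta]$ be the order of the pole of $\psi$, with $s=0$ if $\psi\in\mathcal O$.

**Step 2: $\dim Z_2/Z_1\le d+\beta+1$.** Put $f=u_2/u_1$, so that $Z_2/Z_1\cong(X+fX)/X$. This space has the same dimension as $(W+fW)/W$, because both dimensions equal the rank of the form $\operatorname{res}(f\xi w)$ on $X\times W$.

Let $w\in W_1$, say $t_2w\equiv t_1w'\pmod I$ with $w'\in W$. Since $t_2v\equiv t_1v'\pmod I$, we get $t_1(w'v-wv')\in I$. Thus $w'v-wv'\in\mathfrak m^{q-a+1}$. This element is orthogonal to $U$, which has all orders in $[0,a-1]$. Hence it lies in $I$.

By (8), $fv-v'\in\mathfrak m^{q-1}$. As $w\in\mathfrak m$, we obtain
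$$(fw-w')v=w(fv-v')-(w'v-wv')\in I .$$
So $fW_1\subseteq W+\mathfrak m^{q-\beta-1}$, which proves the bound.

**Step 3: the later increments.** We first show that
$$\mathfrak m^{q+a-j-s}\subseteq Z_j\qquad(2\le j\le m+1).\tag{9}$$
For $s=0$ this is (P1). For $s>0$, the series
$$u_1t_2-u_2t_1=\tau^q(\psi t_2-t_1\theta\psi)$$
has order exactly $q+a-2-s$, because $p\nmid a-1+s$. Its products with $V$ lie in $Z_2$. As $b\ge s$, this and (P1) give (9) for $j=2$. The other cases follow from (P3), since $m+s<a$.

Let $N_j$ be the least integer with $\mathfrak m^{N_j}\subseteq Z_j$. If $M\in R_j$ and $\mu(M)$ has order $n$, then $n\ge q-s-j+1$. By (P2), $Z_j$ has all the orders $n,\dots,n+a-1$. With (9), this gives $\mathfrak m^n\subseteq Z_j$. Hence
$$\mu(R_j)\subseteq\mathfrak m^{N_j}\qquad(2\le j\le m+1).\tag{10}$$

Let $2\le j\le m$. Each element of $V_{j-1}$ is the last coordinate of $\theta M$ for some $M\in R_j$, and $\mu(\theta M)\in\mathfrak m^{N_j-1}$. By (P1) and (P2),
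$$u_{j+1}(UV_{j-1}+I)\subseteq Z_j+\mathfrak m^{N_j-1}.$$
Therefore
$$\dim Z_{j+1}/Z_j\le\rho_{j-1}+1.\tag{11}$$

For $j=2$ there is a second bound. The space $X_2\subseteq\mathfrak m^{a-2}$ has codimension $a-1+g-e_1$ in $X$. With $v$ as in Step 1, the space $Uv$ has the orders $\beta+1,\dots,a-3$. So
$$\dim X/(X_2+Uv)\le g+2-e_1+\beta\le g+1 .$$
Moreover,
$$u_3(X_2+Uv)\subseteq Z_2+\mathfrak m^{q+a-4-s}.$$
For $Uv$ this follows from (8) and (P2) applied to $\theta M_0$. For $X_2$ it follows from $u_3I=\mathfrak m^{q+a-3}$ and $u_3t_i-u_it_3\in\mathfrak m^{q+a-4-s}$ for $i=1,2$. By (9),
$$\dim Z_3/Z_2\le g+3.\tag{12}$$

**Step 4: the dimension count.** From now on put
$$j=m+1,\qquad\delta=a-j\ge2,\qquad N=N_j,\qquad Z^*=Z_j+\mathfrak m^{N-1}.$$
We have $\dim Z_1/\mathfrak m^{q+a-1}=\ell$. So Step 2, (11), (12) and (7) give
$$\dim Z^*/\mathfrak m^{q+a-1}\le\ell+(d+\beta+1)+(m-1+E)+1<|2A+B|+m .$$

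Compare this with the unperturbed spaces
$$Y_i=t_1X+\dots+t_iX+I=UX_i.$$
For $m\le i<a$, (3) gives $t_{i+1}(X\cap\mathfrak m)\subseteq Y_i$, so $\dim Y_{i+1}/Y_i\le1$. The space $Y_a=U^2V+I$ has dimension at least $|2A+B|$ modulo $I$. Thus
$$\dim Y_j/\mathfrak m^{q+a-1}\ge|2A+B|-(a-j)+(a-1)=|2A+B|+m .$$
Consequently $Y_j\not\subseteq Z^*$.

**Step 5: $\psi$ has no pole.** Suppose $s>0$. Since $V_m=V^+$, some $M\in R_{m+1}$ has last coordinate of order $1$. Apply (6) with $m$ in place of $j$. As $(-s)_{m-1}(1-s-a)\ne0$ in $\mathbb F_p$, the series $\mu(M)$ has order $q-s-m+1$.

By (10), $Z^*$ then contains $\mathfrak m^{q-s-m}$. That space contains $I$ and $(u_i-t_i)X$ for all $i\le j$. So $Y_j\subseteq Z^*$, a contradiction.

Hence $\psi\in\mathcal O$ and $Y_j=Z_j+I$. It follows that
$$I\not\subseteq Z^*,\qquad q+2\le N\le q+\delta.$$

**Step 6: improving $\psi$.** Keep $N$ and $Z^*$ fixed. Adding an element of $\mathfrak m^{N-q+j-2}$ to $\psi$ changes $u_1,\dots,u_j$ by elements of $\mathfrak m^{N-1}$. After any such change we still have $\psi\in\mathcal O$ and $Z_j\subseteq Z^*$. In particular,
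$$I\not\subseteq Z_j.\tag{13}$$

For each such $\psi$, consider the largest $n\le q+\delta$ with $\mu(R_j)\subseteq\mathfrak m^n$. Choose $\psi$ to maximise $n$. Then $n\ge N$ by (10). Also $\mathfrak m^n\subseteq Z_j$ by (P1) and (P2), and $\mu(R_{j+1})\subseteq\mathfrak m^{n-1}$ by (4). We claim that
$$u_{j+1}(X\cap\mathfrak m)\subseteq Z_j+\mathfrak m^{n-1},\tag{14}$$
$$u_{j+1}(X\cap\mathfrak m^2)\subseteq Z_j\qquad\text{if }n<q+\delta.\tag{15}$$

Since $\psi\in\mathcal O$, we have $X_j=u_1V+\dots+u_jV+I$. By (3) and comparison of orders,
$$X\cap\mathfrak m=UV^++X_j,\qquad X\cap\mathfrak m^2=U^+V^++X_j.$$
Both claims now follow from three observations:

- For $i\le j$ we have $u_{j+1}u_iV\subseteq u_iX\subseteq Z_j$.
- We have $u_{j+1}I=\mathfrak m^{q+\delta-1}$.
- Since $V^+=V_j$, (P2) gives $u_{j+1}UV^+\subseteq Z_j+\mathfrak m^{n-1}$ and $u_{j+1}U^+V^+\subseteq Z_j+\mathfrak m^n=Z_j$.

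Next we show that
$$\mathfrak m^{n-1}\not\subseteq Z_j.\tag{16}$$
Otherwise, by (14), $Z_{j+1}$ is spanned by $Z_j\subseteq\mathfrak m^\delta$ and one element of order $\delta-1$. Then $Z_{j+1}\cap I=Z_j\cap I$, so $Z_j\cap I$ is $\theta$-stable. It contains $\mathfrak m^{q+\delta}$, and $q+1,\dots,q+\delta$ are prime to $p$. Hence it contains $I$, contradicting (13).

Now suppose $n<q+\delta$. Let $M\in R_{j+1}$ have last coordinate in $\mathfrak m^2$, and let $u\in U$ have order $0$. By (15) and (P2), $u\mu(M)\in Z_j$. By (16), $\mu(M)\in\mathfrak m^n$. Therefore, as a linear function of $M\in R_{j+1}$, the coefficient of $\tau^{n-1}$ in $\mu(M)$ is a constant multiple of the coefficient $\gamma$ in (6).

Put $\nu=n-q+j-2$. Then $j\le\nu\le a-3$, so $(\nu)_{j-1}(\nu+1-a)\neq0$. By (6), adding a suitable multiple of $\tau^\nu$ to $\psi$ gives $\mu(R_{j+1})\subseteq\mathfrak m^n$. This change is permitted because $n\ge N$.

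After the change, both $\mu(M)$ and $\theta\mu(M)$ lie in $\mathfrak m^n$ for every $M\in R_j$. Since $p\nmid n$, this forces $\mu(R_j)\subseteq\mathfrak m^{n+1}$, contradicting maximality. Hence $n=q+\delta$.

**Step 7: conclusion.** We have $\mu(R_j)\subseteq\mathfrak m^{q+a-j}$. Repeated use of (4) gives $\mu(R_{a-1})\subseteq\mathfrak m^{q+1}$.

An element of $U^+V^+\cap I$ has the form $\sum_{i<a}t_iv_i$, with all $v_i\in V^+$ and $M=(v_i)\in R_{a-1}$. It is congruent to $\mu(M)$ modulo $\mathfrak m^{q+1}$, so it lies in $\mathfrak m^{q+1}$. Lemma 5 gives a $pq$-lift.

Finally, (16) and (P3) show that $\mathfrak m^{q+a-3}\not\subseteq Z_2$, whereas $\mathfrak m^{q+a-2}\subseteq Z_2$. So $Z_2^\perp$ contains an element $\varphi$ of order exactly $2-a$. The series $w=\varphi u_1$ and $w'=\varphi u_2$ lie in $W$ and satisfy $t_2w\equiv t_1w'\pmod I$. Thus $w\in W_1$, and $w$ has order $1$. ∎

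## 5. Proof of Theorem 1

We prove that every trio in each of the following classes is structured:

1. $a,b,c\ge3g+6$;
2. $b\ge g+2$ and $a,c\ge5g+5$;
3. $a,b\ge\frac52g+5$ and $c\ge6g+6$.

With $g=r+1$, these are the cases of Theorem 1 after permuting the sets.

Fix a class, and put $\eta=\frac13$, $1$ or $\frac25$ respectively. Suppose the class contains a trio that is not structured, and choose one of least genus. By Lemma 4(a), neither $(A,B)$ nor $(A,C)$ has a lift.

*The trio is maximal.* If an element could be added to one of its sets, the new trio would have genus $g-1$ and lie in the class. It would be structured, and then so would the original. Hence each set is the complement of minus the sum of the other two, and Sections 3 and 4 apply.

*Condition (1) holds.* Suppose $\emptyset\ne B'\subseteq B$, put $e=|B\setminus B'|$, and suppose $|A+B|-|A+B'|=e+\sigma$ with $\sigma>\eta e$. Let $C'\supseteq C$ be the complement of $-(A+B')$. The trio $(A,B',C')$ has genus $g-\sigma<g$. It lies in the class because $e<\sigma/\eta$, so it is structured. By Lemma 4(b), $(A,C')$ has a lift. Then so does $(A,C)$, a contradiction.

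In class 1, the same argument gives (1) for the pair $(A,C)$.

*In classes 1 and 3, $\rho_i\le2e_i-2$ for $i<m$.* Put $e=e_i$, so that $2\le e\le g+1$. Since $\eta\le\frac25$ and $b\ge\frac52g+5$, the quantity $\max(\eta,g/(b-e))$ is less than $\frac12$ for $e=2$, and less than $\frac23$ in all cases. Lemma 6 gives $\rho_i<2e-1$. By (2),
$$E\le\min(2e_1-2,\ g+2)+2(g+1-e_1).\tag{17}$$

Put $\Delta=|2A+B|-|A+B|$. By Cauchy–Davenport, $\Delta\ge\min(a-1,c)$. If a pair satisfies (7) for every $q$ and every $q$-lift, then Proposition 8 and Lemma 3 give it a lift. We now obtain a contradiction in each class.

**Class 1.** Interchanging $B$ and $C$ if necessary, assume $e_1(A,C)\le e_1(A,B)$. Consider $(A,B)$ with $q=p$. Lemma 7 identifies $W/I$ and $W_1/I$ with the spaces $V$ and $V_1$ of the pair $(A,C)$. Hence $d=e_1(A,C)\le e_1$. By (5) and (17),
$$d+\beta+E+2\le e_1+(e_1-1)+(g+2)+2(g+1-e_1)+2=3g+5\le\Delta .$$
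The second conclusion of Proposition 8 now says that $\beta(A,C)=0$.

For the pair $(A,C)$, at every $q$, we therefore have $\beta=0$, $d\le g+1$ and $E\le2g$. So
$$d+\beta+E+2\le3g+3\le\min(a-1,b)\le|2A+C|-|A+C| .$$
Thus $(A,C)$ has a lift, a contradiction.

**Class 2.** We claim that $\rho_i\le3e_i-2$ for $i<m$. Put $e=e_i\ge2$. If $e\ge g/2+1$, this follows from $\rho_i\le e+g$. Otherwise
$$2(e-1)(g+2-e)-eg=(e-2)(g+2-2e)\ge0 .$$
So $e\max(1,g/(b-e))\le2e-2$, and the claim follows from Lemma 6.

Hence $E\le3g+m-1$. By Lemma 7 and (5), at every $q$,
$$d+\beta+E+2\le(g+1)+3g+(\beta+m-1)+2\le5g+4\le\Delta .$$
Thus $(A,B)$ has a lift, a contradiction.

**Class 3.** Put $y=e_1-1$. By Lemma 7, (5) and (17), at every $q$,
$$d+\beta+E+2\le3g+3+\min(2y,g+2)-y\le\tfrac72g+4 .$$
As $(A,B)$ has no lift, we must have $\Delta<\frac72g+4$.

Let $C'$ be the complement of $-(2A+B)$. Then $|C'|=c-\Delta>\frac52g+2$, and so $|C'|\ge\frac52(g-1)+5$. The trio $(A,C',A+B)$ has genus $\Delta+1-a<g$. Since $|A+B|\ge6g+9$, it lies in class 3, so it is structured.

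By Lemma 4(b), $(A,A+B)$ has a lift. But $A+B$ contains a translate of $B$, so $(A,B)$ has a lift. This contradiction completes the proof. ∎

## 6. Two applications

### Sum-free sets

The following conclusion was proved, for large $p$, above density $0.318$ by Deshouillers and Lev [DL], and above density $0.313$ in [CGG].

**Corollary 9.** *If $A\subseteq\mathbb Z/p\mathbb Z$ is sum-free and $k=|A|\ge(3p+9)/10$, then some nonzero dilate of $A$ lies in $[k,p-k]$.*

*Proof.* The complement $C$ of $A-A$ contains $A$. So the trio $(A,-A,C)$ has genus $g\le p+1-3k$ and lies in class 1.

After a dilation, $A$ lies in an interval with $k+g$ elements, and $A-A$ contains an interval $J$ with $2k-1$ elements. We have $J\subseteq[-(k+g-1),k+g-1]$, which is a proper interval of $\mathbb Z/p\mathbb Z$. Since $k>g$, the interval $J$ contains $0$. By symmetry, $A-A\supseteq[-(k-1),k-1]$. Finally, $A$ is disjoint from $A-A$. ∎

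### Tori

Bilu [B] conjectured an analogue of $(\ast)$ in $\mathbb T^n=(\mathbb R/\mathbb Z)^n$ and proved it for sets of small measure. Candela and de Roton [CR] obtained high-density results on the circle with very small constants. Transference from $\mathbb Z/p\mathbb Z$, as in those papers, gives the following. Here $|\cdot|$ denotes Haar measure.

**Corollary 10.** *Let $A,B\subseteq\mathbb T^n$ be compact, let $C$ be the complement of $-(A+B)$, and put $\gamma=|A+B|-|A|-|B|$. Assume $A,B,C$ have positive measure. Suppose all three measures exceed $3\gamma$, or one exceeds $\gamma$ and the other two exceed $5\gamma$. Then some nonzero character $\mathbb T^n\to\mathbb T$ maps each $S\in\{A,B,C\}$ into an arc of length $|S|+\gamma$.*

*Proof.* Let $A_i$ and $B_i$ be the unions of the closed dyadic cubes of side $2^{-i}$ that meet $A$ and $B$. Define $C_i$ and $\gamma_i$ from them. Then $A_i\downarrow A$, $B_i\downarrow B$, $C_i\uparrow C$ and $\gamma_i\to\gamma$. For large $i$ the hypotheses still hold, and they force $\gamma_i<1/10$. Fix such an $i$.

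Choose subgroups $G_p\subset\mathbb T^n$ of prime order that equidistribute as $p\to\infty$. Apply Section 5 to the traces of $A_i,B_i,C_i$ on $G_p$. This gives injective characters of $G_p$ mapping the trace of each $S_i$ into an arc of length $|S_i|+\gamma_i+o(1)$.

Along a subsequence the arcs converge, and the graphs of these characters converge in the Hausdorff metric to a closed subgroup $H\subseteq\mathbb T^n\times\mathbb T$. This subgroup projects onto both factors. Its fibre over an interior point of $S_i$ lies in the corresponding limit arc.

The shortest limit arc has length at most $(1-\gamma_i)/3+\gamma_i<2/5$. It therefore contains no coset of a nontrivial subgroup of $\mathbb T$. Hence $H$ is the graph of a nonzero character $\chi_i$. By continuity, $\chi_i$ maps each $S_i$ into its arc.

Fix $i_0$ with $|C_{i_0}|>0$. For large $i$, the character $\chi_i$ maps one of $A,B,C_{i_0}$ into an arc of length $2/5$. The corresponding Fourier coefficient is then bounded away from zero. By Bessel's inequality, only finitely many characters occur. Pass to a subsequence on which $\chi_i$ is constant and the arcs converge. ∎
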